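\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\Rat}{{\mathbb Q}}
\newcommand{\Zed}{{\mathbb Z}}
\newcommand{\Gr}{{\mathrm{Gr}}}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Efficient triangulations and smoothings]{Efficient triangulations and smoothings\\ of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed, simply connected smooth manifold of dimension at least five, we determine up to a polynomial the number of simplices needed for a triangulation and the volume needed for a metric of bounded geometry. The first depends only on the homotopy type and the number of digits in the Pontryagin classes, while the second also depends on the size of the Pontryagin numbers. It follows that if such a manifold is an oriented or spin boundary, then it has a filling with polynomially many simplices, whatever the local geometry of its triangulation.
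\end{abstract}

\subjclass[2020]{Primary 57R05; Secondary 57R15, 57R65, 53C23, 55S45}
\keywords{triangulation, smoothing, bounded geometry, spin bordism, surgery}

\maketitle

\section{Introduction}

This paper measures the cost of passing between a triangulation of a manifold and an explicit smoothing. Algorithms work with the former, while the tangent bundle and its structures are defined by the latter. Budney's encoding of spin structures \cite{Bud} avoids the passage by working near the dual $2$-skeleton, where a triangulation is easily smoothed. Further out, links of simplices are triangulated spheres that can be extremely hard to simplify. We show that for simply connected manifolds of high dimension, only the Pontryagin numbers can make the passage expensive.

Let $M$ be a closed, smooth, simply connected $n$-manifold. We compare four numbers.
\begin{itemize}
\item $t(M)$ is the least number of $n$-simplices in a triangulation of the PL manifold underlying $M$. No bound is placed on the links. Allowing unordered delta complexes changes $t(M)$ by a bounded factor.
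\item $v(M)$ is the infimum of the volumes of metrics on $M$ with $|\mathrm{sec}|\le 1$ and injectivity radius at least $1$.
\item $h(M)$ is the least $N$ such that $M$ is homotopy equivalent to a simplicial complex with at most $N$ simplices, on which the rational Pontryagin classes of $M$ have cocycles with values in $[-2^N,2^N]$.
\item $p(M)$ is the largest absolute value of a Pontryagin number of $M$. It is $0$ unless $4$ divides $n$.
\end{itemize}
Write $a\approx b$ if $a\le C(1+b)^C$ and $b\le C(1+a)^C$, where $C$ depends only on $n$.

\begin{thm}\label{main}
For closed, smooth, simply connected manifolds of dimension $n\ge5$,
$$t(M)\approx h(M)\qquad\text{and}\qquad v(M)\approx h(M)+p(M).$$
\end{thm}

Thus $v(M)\approx t(M)$ when $4$ does not divide $n$. By Novikov's theorem on rational Pontryagin classes, both $t$ and $v$ are homeomorphism invariants up to a polynomial.

\begin{cor}\label{bord}
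Let $M$ be as in Theorem \ref{main}. If $M$ is an oriented (respectively spin) boundary, then $M$ is diffeomorphic to the boundary of an oriented (respectively spin) manifold that has a triangulation with at most $C\,t(M)^C$ simplices, where $C$ depends only on $n$.
\end{cor}

The proof never simplifies a given triangulation. It discards the triangulation and rebuilds $M$ by Browder--Novikov surgery. A metric of small volume has small Pontryagin cocycles and a small fundamental cycle, whereas on the complex in the definition of $h(M)$ both may be exponentially large. The main step is to make them small at the same time. We do this inside a Postnikov tower, where a large coefficient can be absorbed into the label of a simplex. We assume familiarity with simplicial sets \cite{May} and simply connected surgery \cite{Br, Wall}.

Section \ref{notation} fixes conventions. The main step is in Section \ref{towers}, and the manifold is rebuilt in Section \ref{rebuild}. Section \ref{triang} completes the proofs, and shows that neither the term $p(M)$ nor simple connectivity can be dropped.

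Gromov \cite{Gr96} asked how the volume of a null-bordism depends on $v(M)$, and suggested a linear bound. Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} proved a polynomial bound, in fact a nearly linear one. For arbitrary triangulations of $3$-manifolds, Costantino and Thurston \cite{CT} found quadratic oriented fillings and quartic spin fillings. Manin and Weinberger \cite{MW} treated PL manifolds with bounded links in all dimensions. For arbitrary triangulations they note a computable bound on null-bordisms, and mention a program that would give a tower of exponentials. They also raise the problem of converting a triangulation to one with bounded links, and use Pontryagin numbers to get a quadratic lower bound for filling spheres by discs. Lim \cite{Lim} has linear bounds for bordisms over certain asphericalization groups. Our results give polynomial bounds for both conversion and null-bordism, for simply connected smooth manifolds taken up to diffeomorphism.

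Several ideas are borrowed. The Postnikov towers are those of \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW}. Proposition \ref{cycles} is an integral relative of Ivanov's proof \cite{Iv} of Gromov's mapping theorem, and its comparison of $2$ with $[2]$ is familiar from the Breen--Deligne resolution. The Appendix uses Higman's linearization of matrices, in the spirit of Vogel's work on homology surgery \cite{Vo}.

We do not treat dimension four, non-smoothable manifolds, or null-bordisms of manifolds with non-trivial fundamental group. The filling in Corollary \ref{bord} need not restrict to a prescribed triangulation of $M$. Our exponents are not explicit, and Gromov's linear conjecture remains open.

\section{Notation, quantitative obstruction theory}\label{notation}

Fix $n\ge5$, put $m=n+2$, and let $N\ge2$ be a parameter. A number is \emph{bounded}, \emph{small} or \emph{moderate} if its absolute value is at most $C$, $N^C$ or $2^{N^C}$ respectively. In each statement, the constants in the conclusion depend only on $n$ and on the constants in the hypotheses. So a construction may be applied to a small number of objects at once, and a bounded number of times in succession. An object is \emph{fixed} if it depends only on $n$. All dimensions of spaces and chains are bounded.

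A matrix is small (or moderate) if it has a small number of rows and columns and its entries are small (or moderate). A moderate integer matrix can be put in Smith form by moderate changes of basis \cite{KB}. Hence its kernel has a moderate basis, and a moderate linear system with an integer solution has a moderate one.

A map is \emph{small} if its Lipschitz constant is small, cells having their standard metrics. A complex is \emph{small} if it has a small number of cells, with small attaching maps. It is \emph{tightly simply connected} if it is connected and every small loop has a small null-homotopy.

A compact Riemannian manifold is \emph{tame} if its volume, the reciprocal of its injectivity radius, and each covariant derivative of its curvature are small. The constants may depend on the order of the derivative. Any boundary has a product collar whose width has small reciprocal. A smooth map is tame if each of its derivatives is small. For a tame embedding we also require that the normal injectivity radius have small reciprocal. Rescaling shows that $v(M)$ is small when $M$ has a tame metric.

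We use three standard principles; compare \cite{CDMW}.
\begin{itemize}
\item[(P1)] A small map between small complexes can be made cellular by a small homotopy, relative to a subcomplex where it is cellular already. This is done by Federer--Fleming radial projections. A small map of simplicial complexes can likewise be made simplicial on a small edgewise subdivision.

\item[(P2)] A small map between tame manifolds can be mollified to a tame map. Transversality and general position can be arranged tamely, with the relevant distances and angles at least $\epsilon$, where $1/\epsilon$ is small. To see this, cover the source by a small number of charts and add to the map, in each chart, a cut-off affine map with random coefficients. For each chart or pair of charts, Yomdin's quantitative Sard theorem \cite{Yo} bounds the probability of failure by $N^C\epsilon^{1/C}$. Now sum over the pairs.

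\item[(P3)] Attaching handles along a tame framed embedding gives a tame manifold. A manifold of bounded geometry and volume $V$ has a triangulation by $O(V)$ simplices, each uniformly bi-Lipschitz to a standard one \cite{CMS, BDG}. So tame manifolds have small triangulations.
\end{itemize}

\begin{thm}[Manin \cite{Ma}, Gromov {\cite[Chapter 7]{Gr99}}]\label{manin}
Let $Y$ be a finite simply connected complex and $d\ge1$. There is a constant $C=C(Y,d)$ such that the class of an $L$-Lipschitz map $S^d\to Y$ has word length at most $C(L+1)^C$ in $\pi_dY$. If the class is zero, the map has a $C(L+1)^C$-Lipschitz null-homotopy.
\end{thm}

Conversely, a class of small word length has a small representative, obtained by adding generators.

For $j\ge2$ let $Q_j$ be a fixed finite CW-complex with one vertex, one $j$-cell and all other cells of dimension at least $j+2$. We choose it to agree with $K(\Zed,j)$ through a dimension that is large compared with $n$ and $j$.

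\begin{lem}\label{cocycle}
Let $(X,X_0)$ be a pair of delta complexes of bounded dimension. A cocycle $u\in Z^j(X,X_0;\Zed)$ is induced by a cellular map $(X,X_0)\to(Q_j,*)$ whose Lipschitz constant is polynomial in $\max|u|$.
\end{lem}
\begin{proof}
Collapse $X_0$ and the $(j-1)$-skeleton, and map each $j$-cell $\sigma$ with degree $u(\sigma)$. Extend over each further skeleton by applying Theorem \ref{manin} to the skeleton of $Q_j$ of the same dimension.
\end{proof}

The next lemma is a version of the lifting lemma of \cite{CDMW}. We consider a fixed bundle $Y\to\Gamma$ of one of two kinds. Either $\Gamma$ is a point and $Y$ is a finite complex, or $\Gamma$ is a closed manifold and $Y$ is the fibrewise one-point compactification of a vector bundle.

\begin{lem}\label{lift}
Let $\theta:Y\to Q$ be a fixed Lipschitz map to a finite complex. Suppose its restriction to a fibre has a homotopy fibre with $\pi_i$ finite for $i\le d$. Let $X$ be a small simplicial complex of dimension at most $d$, and let $\zeta:X\to\Gamma$ and $u:X\to Q$ be small maps. Then any lift $s:X\to Y$ of $\zeta$ with $\theta s\simeq u$ is homotopic through lifts to a small lift.

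In the second case, suppose $\theta(\infty)=*$, that $s=\infty$ on a subcomplex $X_0$, and that $\theta s\simeq u$ relative to $X_0$. Then the homotopy of $s$ can be taken relative to $X_0$.
\end{lem}
\begin{proof}
By (P1), and parallel transport for a fixed connection, we may take $\zeta$ and $u$ simplicial. The lift $s$ and the homotopy $\theta s\simeq u$ form a section of a fibration over $X$. This fibration is pulled back along $(\zeta,u)$ from a fixed one over $\Gamma\times Q$, and its fibre is the homotopy fibre in the statement.

Suppose that on each simplex of dimension less than $i$ the section belongs to a fixed finite list of Lipschitz maps. On an $i$-simplex there are then finitely many possibilities for $(\zeta,u)$ and for the boundary values. Each has finitely many homotopy classes of extensions. Add one Lipschitz representative of each class to the list, and deform the section to these by homotopy extension. Simplices of $X_0$ need no change.
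\end{proof}

\begin{lem}\label{frame}
Let $\nu$ be an oriented vector bundle over a sphere, of bounded rank, with a small classifying map and a small stable trivialization. If the latter is homotopic to the stabilization of a trivialization of $\nu$, then that trivialization and the homotopy can be chosen small.
\end{lem}
\begin{proof}
Apply Theorem \ref{manin} to oriented Grassmannians. It gives a small trivialization of $\nu$. This differs stably from the given one by an element of $\pi_j\mathrm{SO}$ of small word length, which lies in the image of $\pi_j\mathrm{SO}_r$, where $r$ is the rank. Both groups are finitely generated, so there is a preimage of small word length. Correct the trivialization by it, and apply Theorem \ref{manin} again to obtain the homotopy.
\end{proof}

\section{Geometry of Postnikov towers}\label{towers}

We work with infinite simplicial sets whose simplices are encoded by strings. A simplex is \emph{short} if its string has small length. Face and degeneracy operators, group operations and twisting functions are required to preserve shortness. A map from a small complex is short if it takes every simplex to a short one.

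Chains are unnormalized. A chain is \emph{moderate} if it is a combination of a small number of short simplices with moderate coefficients. It is \emph{small} if the coefficients are small as well. It is \emph{reducible} if it is a small chain plus the boundary of a moderate chain.

The $d$-simplices of $K(A,j)$ are the $A$-valued $j$-cocycles on $\Delta^d$. Here $A$ is a sum of a small number of cyclic groups, each infinite or of moderate order. Integers are written in binary unless we say otherwise. A \emph{tower} is a sequence $E=E_r\to\cdots\to E_0=B$ of bounded length, where $B$ is a fixed finite simply connected simplicial set and
$$E_i=K(A_i,j_i)\times_{\tau_i}E_{i-1},\qquad j_i\ge2,$$
is a principal twisted product.

\begin{lem}\label{absorb}
Let $G=K(A,j)$, and let $I$ be the kernel of the augmentation $\Zed[G]\to\Zed$. Let $Y$ be the reduced chain complex of an encoded pointed simplicial set. In the degreewise tensor product $I\otimes Y$, every moderate chain with small boundary is reducible.
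\end{lem}
\begin{proof}
We prove this for $d$-chains $x$ of $I^{\otimes w}\otimes Y$, by descending induction on $w\ge1$. If $w>d$ then the Alexander--Whitney map vanishes in degree $d$, because $I_0=0$. The Eilenberg--Zilber homotopy $H$ has a bounded number of terms, and $x=H\partial x+\partial Hx$ is reducible.

Let $w\le d$. The elements $\langle g\rangle=[g]-[0]$ with $g\ne0$ form a basis of $I$. Define simplicial homomorphisms, acting on the first one or two tensor factors, by
$$[2]\langle g\rangle=\langle2g\rangle,\qquad D\langle g\rangle=\langle g\rangle\otimes\langle g\rangle,\qquad \mu(\langle g\rangle\otimes\langle g'\rangle)=\langle g+g'\rangle-\langle g\rangle-\langle g'\rangle.$$
Then $[2]=2+\mu D$. Let $x_l$ be $x/2^l$ with coefficients rounded towards zero. We have $x_0=x$, and $x_J=0$ for some small $J$. The coefficients of $x_l-2x_{l+1}$ are $0$ or $\pm1$. The chain $\partial x_l$ is small, since it differs from $2^{-l}\partial x$ by the boundary of a chain with coefficients in $(-1,1)$. Now
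$$x=\sum_{l<J}\big([2]^lx_l-[2]^{l+1}x_{l+1}\big)=\sum_{l<J}[2]^l(x_l-2x_{l+1})-\mu(y),$$
where $y=\sum_{l<J}D[2]^lx_{l+1}$. The map $[2]^l$ adds at most $l$ digits to each label, so the sum on the right is a small chain. The chain $y\in I^{\otimes(w+1)}\otimes Y$ is moderate with small boundary. It is reducible by induction, and hence so is $x$.
\end{proof}

\begin{prop}\label{cycles}
Let $E\to B$ be a tower.
\begin{enumerate}
\item A moderate chain of $E$ with small boundary is reducible if its image in $B$ is reducible.
\item Every moderate cycle of $B$ is the image of a moderate chain of $E$ with small boundary.
\end{enumerate}
\end{prop}
\begin{proof}
Consider one stage $G\times_\tau E'\to E'$, and let $\mathcal K$ be the kernel of the map on chains. We claim that a moderate chain of $\mathcal K$ with small boundary is reducible within $\mathcal K$.

Filter $\mathcal K$ by the skeleta of $E'$. Suppose $e$ is a degeneracy of a nondegenerate $i$-simplex. Then $d_0e$ lies in the $(i-1)$-skeleton unless $e$ is in the image of $s_0$, and in that case $\tau(e)=0$. So the $i$-th quotient of the filtration is the untwisted complex $I\otimes Y$, where $Y$ is the chain complex of the $i$-skeleton modulo the $(i-1)$-skeleton. By Lemma \ref{absorb} we can lower the filtration of our chain by subtracting a small chain and the boundary of a moderate one. Its boundary stays small. A bounded number of such steps proves the claim.

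Let $s$ be the linear map on chains given by $s(e)=(0,e)$. For (1), suppose the image of $x$ in $E'$ is $z+\partial b$, with $z$ small and $b$ moderate. The claim applies to $x-sz-\partial sb$, so $x$ is reducible.

For (2), let $y$ be a moderate chain of $E'$ with small boundary. The chain $\partial sy-s\partial y$ lies in $\mathcal K$ and has small boundary. So it equals $z+\partial b$, with $z$ small and $b\in\mathcal K$ moderate. Then $sy-b$ lifts $y$ and has small boundary. Both parts follow by induction up the tower.
\end{proof}

Next we replace a tower by a small complex that contains a given cycle. In the rest of this section, delta complexes are ordered and have dimension at most $m$. A simplicial set gives such a complex when we forget its degeneracies and keep all simplices of dimension at most $m$. Products and mapping cylinders of simplicial maps are understood in this way.

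A \emph{model} of $E$ is a short $m$-connected map $K\to E$, where $K$ is a small, tightly simply connected delta complex. We call $E$ \emph{modelled} if every short map $L\to E$ from a small delta complex extends to a model $K\supset L$. By taking a mapping cylinder, it is enough that the map factor through a model.

\begin{prop}\label{models}
The total space of a tower is modelled.
\end{prop}
\begin{proof}
The base $B$ is a model of itself. So the proposition follows from steps (1) and (3) below.

(1) \emph{If $E$ and a simplicial abelian group $G$ are modelled, so is $G\times_\tau E$.} Given $L\to G\times_\tau E$, extend its projection to a model $K\to E$. For each $i$-simplex $\sigma$ of $K$, the pullback of the bundle to $\Delta^i$ is $G\times\Delta^i$, by an isomorphism preserving shortness in both directions. This product is modelled: multiply models of $G$ by $\Delta^i$.

We choose models $K'_\sigma\to G\times\Delta^i$ by induction on $i$. The models chosen for the proper faces of $\sigma$ glue to a small complex with a short map to $G\times\Delta^i$. If $\sigma$ lies in $L$, adjoin the given lift of $\sigma$. Extend the result to a model $K'_\sigma$.

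The union $K'$ of the $K'_\sigma$ is small and contains $L$. It is the homotopy colimit of the $K'_\sigma$ over the faces of $K$, just as the bundle over $K$ is the homotopy colimit of the $G\times\Delta^i$. So $K'\to G\times_\tau E$ is $m$-connected. Choose a base point over each vertex of $K$ and a small path over each edge. Since the $K'_\sigma$ are tightly simply connected, a small loop in $K'$ deforms to a product of these paths. We contract it triangle by triangle over a small disc in $K$.

(2) \emph{If $a$ is small and $j\ge2$, then $K(\Zed^a,j)$ with integers written in unary is modelled.} A short map from $L$ is now a list of small cocycles $u_1,\dots,u_a$. Let $g_\alpha:L\to Q_j$ be the maps from Lemma \ref{cocycle}. The product $(Q_j)^a$ has too many cells, but its $m$-skeleton $S$ is small, and we move the product of the $g_\alpha$ into $S$.

Give each $d$-simplex of $L$ the coordinates $1\ge s_1\ge\cdots\ge s_d\ge0$. Define $\phi_\alpha:L\to L$ by applying the function
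$$s\longmapsto\min\{1,\max\{0,\,as-\alpha+1\}\}$$
to every coordinate. This map is small, and homotopic to the identity through maps preserving each simplex. If exactly $d_\alpha$ coordinates of a point lie in the interval $((\alpha-1)/a,\alpha/a)$, then $\phi_\alpha$ takes the point into the $d_\alpha$-skeleton. As $\sum d_\alpha\le d$, the map $g=(g_\alpha\phi_\alpha)_\alpha$ is a small cellular map $L\to S$. It induces the cocycles $u_\alpha$.

By (P1), the mapping cylinder of $g$ can be replaced by a small triangulated complex $F\supset L$, with a small cellular equivalence $F\to S$ extending $g$. The inverse equivalence and the homotopies are small too. The $j$-cells of $S$ give small cocycles on $F$ extending the $u_\alpha$. Since $S$ has no $1$-cells, $F$ is tightly simply connected. Its $m$-skeleton is the required model.

(3) \emph{$K(A,j)$ is modelled.} Let $u$ be the cocycle of a short map $L\to K(A,j)$. Choose a small $J$ so that $2^J$ exceeds the absolute values of the entries of $u$ and the orders of the finite cyclic summands of $A$. Present each cyclic summand by generators $e_0,\dots,e_J$, where $e_l$ stands for $2^l$, and relations $e_{l+1}-2e_l$. For a summand $\Zed/d$ add the relation given by the binary digits of $d$. We obtain an exact sequence
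$$0\to\Zed^b\xrightarrow{\ R\ }\Zed^a\to A\to0$$
with $R$ small. Lift $u$ to a $\Zed^a$-valued cochain $\tilde u$ by taking signed binary digits, using representatives in $[0,d)$ for $\Zed/d$. Then $\delta\tilde u=Rw$ for a unique cocycle $w$. The coefficients in $w$ of the added relations are bounded. The others are the carries in a binary sum with a bounded number of terms, so they are bounded too.

Let $G'$ be the simplicial group of pairs of cochains $(\tilde u,w)$ with $\delta\tilde u=Rw$, written in unary. It is a twisted product $K(\Zed^a,j)\times_\tau K(\Zed^b,j+1)$ with $\tau$ given by a small matrix, so it is modelled by (1) and (2). The map $G'\to K(A,j)$ preserves shortness and is onto with contractible kernel. We have just lifted $L$ to $G'$, which completes the proof.
\end{proof}

\section{Rebuilding a manifold from its homotopy type}\label{rebuild}

In this section $h(M)\le N$. Put $q=2m+3$, and let $\Gr$ be the Grassmannian of oriented $q$-planes in $\Real^{2q}$. Let $\nu_M$ be the normal bundle of $M$ of rank $q$.

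\begin{prop}\label{target}
There are a small, tightly simply connected simplicial complex $K$ of dimension at most $m$, a subcomplex $K_0$, and an $m$-connected map $\rho:K\to M$ with the following properties.
\begin{enumerate}
\item The bundle $\rho^*\nu_M$ is classified by a small map $\zeta:K\to\Gr$.
\item The image in $H_n(K,K_0)$ of $[M]\in H_n(K)$ is represented by a small relative cycle $z$.
\item If $p(M)\le N$ then $K_0$ is empty. Otherwise $K_0$ is $(m-1)$-connected and tightly simply connected, and $\rho$ is constant on it.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be the complex in the definition of $h(M)$. The rational classes $p_i(\nu_M)$ are polynomials in the $p_i(M)$, so they have moderate cocycles. If an integral cocycle equals such a cocycle plus $\delta b$, subtracting $\delta\lfloor b\rfloor$ makes it moderate. So the integral classes $p_i(\nu_M)$ have moderate cocycles on $X$. By Smith form, $[M]$ has a moderate cycle.

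A simplicial set has \emph{polynomial-time homology} if its chain complex is joined by polynomial-time chain equivalences to a complex whose matrices, in each fixed degree, are computable in polynomial time. By \cite[Theorem 1.2]{CKMVW}, the Postnikov system of $X$ through its $m$-th stage $X\to X[m]$ can be chosen with polynomial-time homology, maps and Postnikov classes. Moreover, polynomial-time homology passes to products, and to pullbacks of the path fibration of $K(A,j+1)$ along polynomial-time maps \cite[Corollary 3.18]{CKMVW}. Solving a moderate linear system, we find polynomial-time cocycles on $X[m]$ that represent the $p_i(\nu_M)$.

Let $\Pi=\prod_{0<4i\le m+2}K(\Zed,4i)$. These cocycles, with zero for $4i>n$, define a map $X[m]\to\Pi$. Fix a finite simplicial set $B$ with an $(m+2)$-connected map to $\Pi$. Let $E$ be the pullback of the path fibration of $\Pi$ along the difference map $B\times X[m]\to\Pi$. Then
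$$E\to B\times X[m]\to B\times X[m-1]\to\cdots\to B$$
refines to a tower, and $E\to X[m]$ is $(m+2)$-connected. Since $E$ has polynomial-time homology, $[M]$ is represented by a moderate cycle $x$ of $E$. Let $x_B$ be its image in $B$.

Suppose $p(M)\le N$. The monomials in the classes of $\Pi$ span $H^n(B;\Rat)$, and their values on $x_B$ are the normal Pontryagin numbers of $M$. So $x_B$ is homologous to a small cycle. As $B$ is fixed, $x_B$ is reducible. By Proposition \ref{cycles}(1), $x$ is homologous to a small cycle $z$. By Proposition \ref{models}, the support of $z$ extends to a model $K\to E$.

Otherwise let $E^0\subset E$ be the fibre over the vertex of $X[m]$. It is an $(m+1)$-connected tower over $B$. Proposition \ref{cycles}(2) lifts $x_B$ to a moderate chain $y$ of $E^0$ with small boundary. Now $x-y$ has image zero in $B$, so it differs by a boundary from a small chain $z$, and $\partial z=-\partial y$. Extend the support of $\partial z$ to a model $K_0$ of $E^0$. Then extend $K_0$, with the simplices of $z$ attached, to a model $K$ of $E$.

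In both cases $K\to X[m]$ lifts up to homotopy to $X\simeq M$, which gives $\rho$. Subdivide twice to make $K$ simplicial. It remains to prove (1). The Pontryagin classes define a fixed map $\theta$ from the $(m+2)$-skeleton of $\Gr$ to $B$, whose homotopy fibre has finite $\pi_i$ for $i\le m$. Let $s$ classify $\rho^*\nu_M$. The two maps $K\to\Pi$, through $B$ and through $X[m]$, are homotopic by the definition of $E$. So $\theta s$ is homotopic to the projection $K\to B$, which is small. Lemma \ref{lift} gives $\zeta$.
\end{proof}

A \emph{tame normal map} is a small map $f:M'\to K$ from a tame manifold, together with a small stable isomorphism between the normal bundle of $M'$ and the bundle classified by $\zeta f$. Choose $\iota:M\to K$ with $\rho\iota\simeq\mathrm{id}$. It is a normal map, with no control on its size.

\begin{prop}\label{PT}
There is a tame normal map $f:(M',\partial M')\to(K,K_0)$ that is normally bordant over $(K,K_0)$ to $\iota$.
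\end{prop}
\begin{proof}
Embed $K$ linearly in $\Real^{n+q-1}\times[0,\infty)$, placing the vertices over consecutive integer points of the moment curve. Give the vertices of $K_0$ height $0$ and the others height $1$. The barycentric coordinates of $K$ are then Lipschitz with small constant. Extend them to the half-space with the same constant, subtract a suitable threshold, discard negative values and normalize. This gives a small map $r:U\to K$ on an $\epsilon$-neighbourhood $U$ of $K$, with $1/\epsilon$ small. It is homotopic to the identity on $K$, and takes points of height $0$ into $K_0$. We may take $U$ to be a small union of cubes of a fine grid. Let $U_0$ be its frontier in the half-space.

Let $Y\to\Gr$ be the fibrewise compactification of the tautological bundle. Embed $M$ in the interior of $U$ by a map homotopic to $\iota$. Its normal bundle is classified by $\zeta r$. So the Pontryagin--Thom construction gives a lift $s:U\to Y$ of $\zeta r$, with zero set $M$ and with $s=\infty$ on $U_0$.

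Let $\theta:Y\to Q_q$ represent the Thom class. The class of $\theta s$ in $H^q(U,U_0)$ is dual to $z$. Push $z$ into the dual $n$-skeleton of the grid by Federer--Fleming projections. This exhibits a small cocycle for the class. By Lemma \ref{cocycle}, $\theta s$ is homotopic relative to $U_0$ to a small map. Since $q$ is odd, $\pi_iS^q$ is finite for $i>q$. So Lemma \ref{lift} deforms $s$ to a small lift, relative to $U_0$.

By (P2), make $\zeta r$ and this lift tame, and make the lift transverse to the zero section. Its zero set is $M'$, and $f$ is the restriction of $r$. The homotopy of lifts gives the normal bordism.
\end{proof}

We now perform surgery in a bounded number of rounds. The algebra that permits this is in the Appendix. We state the result for a general target, as we will also apply it to $\partial M'$.

\begin{prop}\label{surgery}
Let $K$ be a small, tightly simply connected complex with a small map $\zeta:K\to\Gr$. Let $f:M'\to K$ be a tame normal map, where $M'$ has dimension $d\ge5$ and its boundary is empty or a homotopy sphere. Put $k=\lfloor d/2\rfloor$. Let $\rho:K\to X$ be a $(k+2)$-connected map to a closed smooth $d$-manifold, such that $\zeta$ classifies $\rho^*\nu_X$.

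Suppose $\rho f$ extends over the cone on $\partial M'$ to a degree one normal map with zero surgery obstruction. Then $\rho f$ can be changed, by surgeries in the interior, to a map whose extension is a homotopy equivalence. The trace of the surgeries can be taken to be a tame normal map to $K$.
\end{prop}
\begin{proof}
(1) \emph{Below the middle dimension.} Suppose that, up to small equivalence, $K$ is obtained from $M'$ by attaching a small number of cells of dimension at least $i$ by small maps. For $i=0$ this holds by the mapping cylinder. Let $i\le k$. By (P2), the attaching maps of the $i$-cells can be made into a tame embedding of a union of spheres. The cells give small stable trivializations of their normal bundles. These destabilize for dimension reasons, and do so tamely by Lemma \ref{frame}.

Do surgery on all these spheres at once. The trace is equivalent to $M'$ with the $i$-cells attached. It is also equivalent to the new manifold with cells of dimension $d+1-i\ge k+1$ attached. By (P1), the supposition now holds for the new manifold and $i+1$.

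After $k+1$ rounds, all the cells have dimension at least $k+1\ge3$. Then $M'$ is tightly simply connected, since small discs in $K$ can be pushed off these cells. The surgery kernel $\Lambda=\pi_{k+1}(f)=\pi_{k+1}(\rho f)$ is generated by the $(k+1)$-cells $x_1,\dots,x_s$.

(2) \emph{The case $d=2k$.} By (P2), the intersection and self-intersection numbers of the $x_i$ are small. The quadratic form on $\Lambda$ is hyperbolic. Apply Proposition \ref{even}. After a small number of trivial surgeries, the kernel has a Lagrangian with a basis made of small combinations of the $x_i$ and the standard spheres in the new summands $S^k\times S^k$.

Represent this basis by tame immersed spheres in general position, with small null-homotopies in $K$. Add a small number of kinks to make each algebraic count of self-intersections zero. Pair the double points and join them by disjoint tame Whitney circles. These bound small discs, as $M'$ is tightly simply connected. Since $k\ge3$, (P2) makes the discs tame, embedded and disjoint, with interiors missing the spheres. Framing a Whitney disc amounts to contracting a small loop in the simply connected Stiefel manifold $V_{k-1}\Real^{2k-2}$, which Theorem \ref{manin} does.

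Do all the Whitney moves at once. The result is a tame embedding of a union of spheres. The quadratic form vanishes on their classes, so their stable framings destabilize \cite[Chapter IV]{Br}. Lemma \ref{frame} makes the framings tame. Surgery on these spheres kills the kernel.

(3) \emph{The case $d=2k+1$.} Represent the $x_i$ by a tame framed link, with exterior $M'_0$. We use the description in \cite[\S6]{Wall}. The parallels $e_i$ and meridians $f_i$ of the link span a hyperbolic form, and the kernel of its map to $H_{k+1}(K,M'_0)$ is a Lagrangian $G$. This map is given by small chains, so $G$ has a moderate basis. Let $\gamma$ and $\delta$ be the matrices of $e$- and $f$-coordinates of that basis. Then $\Lambda=\coker\gamma$, and surgery on the link produces the kernel $\coker\delta$.

Adding trivial components to the link replaces $(\gamma,\delta)$ by $(\gamma\oplus I,\delta\oplus0)$. Passing the $i$-th component through the $j$-th a signed total of $\chi_{ij}$ times replaces $\delta$ by $\delta-(\chi+\eta\chi^T)\gamma$, where $\eta=(-1)^{k+1}$. If $\chi$ is small, these crossing changes can be made along disjoint tame arcs, and the link stays tame.

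So Proposition \ref{odd} gives one round of tame surgery that makes the kernel free. The new kernel is generated by the meridians, which are small spheres with small null-homotopies in $K$. A second application of Proposition \ref{odd} makes the kernel zero.
\end{proof}

\begin{prop}\label{vbound}
If $h(M)\le N$ and $p(M)\le N$, then $v(M)$ is small.
\end{prop}
\begin{proof}
Here $K_0$ is empty. Proposition \ref{PT} gives a closed tame $M'$, with $\rho f$ normally bordant to the identity of $M$. By Proposition \ref{surgery} we may assume $\rho f$ is a homotopy equivalence. By Novikov's uniqueness theorem \cite[Chapter II]{Br}, $M$ is diffeomorphic to $M'\#\Sigma$ for some $\Sigma$ in the finite group $bP_{n+1}$. This connected sum is tame.
\end{proof}

\section{Triangulations and spin bordism}\label{triang}

A single cone point is enough to carry large Pontryagin numbers.

\begin{prop}\label{tbound}
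If $h(M)\le N$, then $t(M)$ is small.
\end{prop}
\begin{proof}
If $p(M)\le N$, use Proposition \ref{vbound} and (P3). Otherwise $4$ divides $n$, so $n\ge8$. Take $f:(M',\partial M')\to(K,K_0)$ from Proposition \ref{PT}, adding a disjoint ball if the boundary is empty.

Combine $f$ with a small degree one collapse to get a tame normal map $\partial M'\to K_0\times S^{n-1}$. As $n-1$ is odd, Proposition \ref{surgery} applies with $X=S^{n-1}$. Attach the trace to $M'$. Now $\partial M'$ is a homotopy sphere.

The bordism in Proposition \ref{PT} provides a manifold $W$ over $K_0$, with boundary $\partial M'$, such that $M'\cup W$ is normally bordant to $M$. As $\rho$ is constant on $K_0$, the manifold $W$ is framed. Its signature is $\sigma(M)-\sigma(M')$, which is small. Coning off its boundary gives a PL normal map to $S^n$. Such a map is determined up to normal bordism by its signature, since $\pi_n(G/PL)=L_n(\Zed)$.

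Take the boundary connected sum of $M'$ with $|\sigma(W)|/8$ suitably oriented copies of the $E_8$ plumbing. The result is tame. With its boundary coned off, it is PL normally bordant to the identity of $M$. Proposition \ref{surgery} gives a tame $M''$ such that $M''\cup\mathrm{cone}(\partial M'')\to M$ is a homotopy equivalence in the same normal bordism class. Since $L_{n+1}(\Zed)=0$, the source is PL homeomorphic to $M$. Triangulate $M''$ by (P3) and cone off the boundary.
\end{proof}

\begin{prop}\label{hbound}
If $t(M)\le N$, then $h(M)$ is small.
\end{prop}
\begin{proof}
Let $X$ be a small simplicial triangulation of $M$. We use Thom's description of the classes $L_i$ \cite[\S20]{MS}. Fix $l>2n$ with $j=n-4i+l$ odd, and fix a map $Q_j\to S^j$ of degree $c\ne0$.

Let $u$ be a moderate integral cocycle on $X$ of degree $n-4i$. By Lemma \ref{cocycle}, the class $c\,u\times[S^l]$ is induced by a map $X\times S^l\to S^j$ with moderate Lipschitz constant. This map is homotopic to one that is simplicial on a subdivision with a moderate number of simplices. The signature of a generic fibre is $\pm c\langle L_i\cup u,[M]\rangle$, so this number is moderate.

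As $u$ runs over a moderate basis of cocycles, the moderate cycles $u\cap[X]$ span $H_{4i}(X;\Rat)$. By Cramer's rule, $L_i$ has a moderate cocycle. The rational Pontryagin classes are polynomials in the $L_i$, so they have moderate cocycles too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{tbound} and \ref{hbound} give $t\approx h$. Proposition \ref{vbound} bounds $v$ by a polynomial in $h+p$. Conversely, $t\le Cv$ by (P3), and $p\le Cv$ by Chern--Weil theory.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bord}]
A boundary has $p(M)=0$, so $v(M)$ is bounded by a polynomial in $t(M)$. By \cite{CDMW}, a null-bordant oriented manifold of bounded geometry and volume $V$ bounds a manifold of bounded geometry whose volume is polynomial in $V$. The same proof applies to spin bordism, as recorded in \cite[\S1.1]{MW}. Triangulate the filling by (P3).
\end{proof}

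\begin{eg}
For $k>1$ with $k\equiv1\pmod{112}$, the $D^4$-bundle over $S^4$ with Euler number $1$ and $p_1=2k$ has boundary the standard $7$-sphere \cite{EK}. Cap it off to get a smooth manifold $M_k$. These manifolds have only finitely many homotopy types, so $h(M_k)=O(\log k)$. Since $p_1^2=4k^2$, we get
$$t(M_k)\le C(\log k)^C\qquad\text{and}\qquad v(M_k)\ge k^2/C.$$
So the term $p(M)$ in Theorem \ref{main} is needed.

The product $M_k\times S^3$ has no Pontryagin numbers, and therefore
$$v(M_k\times S^3)\le C(\log k)^C.$$
These products are distinguished by $p_1$. Hence a single homotopy type can contain $\exp(V^{1/C})$ homeomorphism types with $v\le V$.

Let $F$ be a surface of genus two. Then $M_k\times F$ also has no Pontryagin numbers, and it has a triangulation with at most $C(\log k)^C$ simplices. Take a metric on it of bounded geometry and volume $V$. On the triangulation given by (P3), $p_1^2$ has a bounded real cocycle. Capping with the fundamental cycle and projecting to $F$ represents $4k^2[F]$ by a cycle of $\ell^1$-norm $O(V)$. The simplicial volume of $F$ is positive, so $V\ge k^2/C$. Thus the formula for $v$ fails without simple connectivity.
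\end{eg}

\section{Appendix}

Here we prove the two facts about integer matrices used in Proposition \ref{surgery}. In each case we first find a moderate solution, and then trade its digits for extra rows and columns.

For $\varepsilon=\pm1$, an $\varepsilon$-quadratic form is a matrix $\psi$ taken modulo matrices $\theta-\varepsilon\theta^T$. We write $\equiv$ for this equivalence, and $\lambda=\psi+\varepsilon\psi^T$. The hyperbolic form $H(\Zed^r)$ on $\Zed^r\oplus\Zed^r$ is $((a,b),(a',b'))\mapsto a^Tb'$.

\begin{prop}\label{even}
Let $\psi$ be a small $\varepsilon$-quadratic form on $\Zed^s$ that descends to a hyperbolic form on $\Lambda=\Zed^s/\ker\lambda$. Then for some small $r'$, the form $\Lambda\oplus H(\Zed^{r'})$ has a Lagrangian with a basis represented by small vectors of $\Zed^s\oplus H(\Zed^{r'})$.
\end{prop}
\begin{proof}
(1) \emph{A moderate Lagrangian.} After adding hyperbolic planes, let $\Lambda$ have rank $2r\ge4$. Identify it with $\Zed^{2r}$ by a moderate basis. By the spectral theorem there is a real isometry $g$ from $\lambda$ to the standard hyperbolic bilinear form, with $g$ and $g^{-1}$ of moderate norm. There is also an integral isometry $\beta$ in the other direction. So $g\beta$ lies in $\mathrm O(r,r)$ or $\mathrm{Sp}_{2r}(\Real)$.

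By reduction theory for Chevalley groups \cite[\S8]{St}, we may choose $\beta$ so that $g\beta=\kappa\,a\,u$ with the following properties. The matrix $\kappa$ is orthogonal. The matrix $u$ is a product of positive root elements, one for each root, with parameters at most $1/2$ in absolute value. The matrix $a$ is diagonal with positive entries $a_1^{\pm1},\dots,a_r^{\pm1}$, and each simple root is at most $2/\sqrt3$ on it. The simple roots are the $a_i/a_{i+1}$, together with $a_{r-1}a_r$ or $a_r^2$. Now $a_1$ is the length of a non-zero vector of $g\Zed^{2r}$, so $1/a_1$ is moderate. Hence all the $a_i^{\pm1}$ are moderate, and so is $\beta$.

If $\varepsilon=-1$, the quadratic refinement has Arf invariant zero. So it is made standard by a product of $O(r)$ transvections modulo $2$. Lift these using vectors with entries $0$ and $1$. In either case we obtain a moderate matrix $V:\Zed^r\to\Zed^s$ whose columns give a basis of a Lagrangian of $\Lambda$.

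(2) \emph{Linearization.} Write $V=\sum_{l=0}^J2^lV_l$, with $J$ small and the entries of $V_l$ in $\{0,\pm1\}$. For $u=(u_0,\dots,u_{2J})\in(\Zed^r)^{2J+1}$ put
$$Pu=\sum_{l=0}^JV_lu_l,\qquad Au=(u_{l+1}-2u_l)_{0\le l<2J}\in\Zed^{r'},\qquad r'=2Jr.$$
Then $A$ is onto, and $Pu=Vu_0$ on $\ker A$. We claim there is a small integer matrix $B$ with
\begin{equation}\label{key}
P^T\psi P\equiv A^TB.
\end{equation}
Given this, the quadratic form vanishes on the image of $u\mapsto(Pu,Au,-Bu)$. This map to $\Lambda\oplus H(\Zed^{r'})$ is split injective, and its image has half the rank. So its columns are the required basis.

As $P^T\psi P$ is equivalent to zero on the summand $\ker A$, equation \eqref{key} has some integer solution $B_1$. We next find a small rational solution of the symmetrized equation. We have $(Pu)^T\lambda Pw=\sum u_l^TV_l^T\lambda V_{l'}w_{l'}$. Work modulo forms $A^TB'+B''^TA$ with $B'$ and $B''$ small. A term in $(u_{l+1},w_{l'})$ may be replaced by the same term in $(2u_l,w_{l'})$, and then in $(u_l,w_{l'+1})$. After a small number of such moves the form becomes
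$$\sum_{i=0}^{2J}u_0^TS_iw_i,\qquad\text{with $S_i$ small and }\sum_i2^iS_i=V^T\lambda V=0.$$
The carries $C_i=2^{-i}\sum_{i'<i}2^{i'}S_{i'}$ are small, and $C_0=C_{2J+1}=0$. Therefore
$$\sum_iS_iw_i=\sum_{i<2J}C_{i+1}(2w_i-w_{i+1}).$$
This shows that $P^T\lambda P=A^TB'+B''^TA$ with $B'$ and $B''$ small. By symmetry, $B_0=(B'+\varepsilon B'')/2$ satisfies $P^T\lambda P=A^TB_0+\varepsilon B_0^TA$.

The matrix $B_1$ satisfies the same equation. Since $A$ is onto, it follows that $B_0-B_1=(\theta-\varepsilon\theta^T)A$ for a rational matrix $\theta$. Let $\theta'$ be its entrywise integer part. Then $B=B_1+(\theta'-\varepsilon\theta'^T)A$ solves \eqref{key}, and it differs from $B_0$ by a small matrix.
\end{proof}

For $\eta=\pm1$, call a matrix \emph{even} if it equals $\chi+\eta\chi^T$ for an integer matrix $\chi$.

\begin{prop}\label{odd}
Let $\gamma,\delta$ be moderate $s\times s$ integer matrices such that $\binom\gamma\delta$ is split injective and $\gamma^T\delta$ is even. Then there is a small even matrix $\Xi$ such that
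$$(\delta\oplus0)-\Xi(\gamma\oplus I)$$
has free cokernel. If $\coker\gamma$ is free, then $\Xi$ can be chosen so that the cokernel is zero.
\end{prop}
\begin{proof}
(1) \emph{A moderate solution.} We may change the basis of the image of $\binom\gamma\delta$, and make mutually dual changes of basis in the two copies of $\Zed^s$. By moderate changes of this kind, arrange that $\gamma=\gamma_1\oplus0$ with $\det\gamma_1\ne0$. The image is a Lagrangian, so it contains all $(0,b)$ with $b^T\gamma=0$. We may therefore also arrange that $\delta=\delta_1\oplus I$. Take $\Xi$ to be zero on the second block. This reduces us to the case $\det\gamma\ne0$.

The matrix $\Phi=\delta\gamma^{-1}$ satisfies $\Phi^T=\eta\Phi$, and
$$(\delta\oplus0)-\Xi(\gamma\oplus I)=\big((\Phi\oplus0)-\Xi\big)(\gamma\oplus I).$$
If $\coker\gamma$ is free, then $\gamma$ is now unimodular and $\Phi$ is even. Enlarge by one row and column if the size is odd, and choose $\Xi$ so that $(\Phi\oplus0)-\Xi$ is the standard hyperbolic matrix. The cokernel is then zero.

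In general, $\Phi$ defines a nondegenerate form on the finite group $\coker\gamma$. For $\eta=1$ it is a quadratic form with values in $\Rat/2\Zed$, and for $\eta=-1$ it is alternating. We claim it is isomorphic to the form $\eta\phi^{-1}$ on $\coker\phi$, for some moderate even matrix $\phi$.

An alternating form is a sum of hyperbolic forms on groups $(\Zed/d)^2$, and each is given by $\left(\begin{smallmatrix}0&d\\-d&0\end{smallmatrix}\right)$. A quadratic form is an orthogonal sum of forms on groups with at most two generators \cite{Wall63}. Each summand is the discriminant form of an even lattice of rank at most $10$ \cite[Corollary 1.10.2]{Ni}. By Hermite reduction \cite[Chapter 9]{Ca}, that lattice has a Gram matrix bounded by a polynomial in its determinant. The number of summands is small, so the claim follows.

Let $Z$ be a moderate integer matrix inducing the isomorphism $\coker\gamma\to\coker\phi$. Then $\Phi-\eta Z^T\phi^{-1}Z$ is even. So there is a moderate even $\Xi$ with
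$$(\Phi\oplus0)-\Xi=\begin{pmatrix}\eta Z^T\phi^{-1}Z&\eta Z^T\\Z&\phi\end{pmatrix}=\begin{pmatrix}\eta Z^T\\\phi\end{pmatrix}\begin{pmatrix}\phi^{-1}Z&I\end{pmatrix}.$$
After multiplying by $\gamma\oplus I$, the right factor is an integer matrix and is onto. The left factor is split injective, because $(Z\ \ \phi)$ is onto. So the cokernel is free.

(2) \emph{Linearization.} Rename the enlarged matrices $\gamma$ and $\delta$, and return to the original bases. Write $\Xi=\chi+\eta\chi^T$ and $\chi=\sum_{l=0}^J2^l\chi_l$, with $J$ small and the entries of $\chi_l$ in $\{0,\pm1\}$. Then $\chi=PT^{-1}R$, where $P=(\chi_0\ \cdots\ \chi_J)$, the matrix $R$ is the inclusion of the first block, and $T$ has blocks $I$ on the diagonal and $-2I$ just below it. The matrix
$$\Xi'=\begin{pmatrix}0&P&\eta R^T\\\eta P^T&0&-\eta T^T\\R&-T&0\end{pmatrix}$$
is small and even. Its lower right $2\times2$ block is unimodular, with Schur complement $\Xi$. Eliminating that block shows that $(\delta\oplus0)-\Xi'(\gamma\oplus I)$ has the same cokernel as $\delta-\Xi\gamma$.
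\end{proof}

\end{document}
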